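\documentclass{amsart}

\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title[Convergence vs. partial integrability]
{Convergence versus partial integrability in Hamiltonian perturbation theory}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We describe all first integrals, formal or analytic in the parameter, of an
analytic deformation of a quasi-convex integrable Hamiltonian near a
nonresonant elliptic equilibrium or invariant torus. If there are $k$
independent formal integrals in $n$ degrees of freedom, then there are $k$
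analytic ones, and the system is preserved by an analytic Hamiltonian action
of a torus of dimension at least $2k-n$. This bound is sharp.
\end{abstract}
\maketitle

\section{Introduction}

Two questions about the first integrals of an analytic Hamiltonian system go
back to Poincar\'e and Birkhoff.

1) {\it Hidden symmetry}. Do first integrals force the system to be invariant
under a torus action, that is, to have a convergent normalization with
respect to some of the angles?

2) {\it Convergence}. If perturbation theory yields first integrals as formal
series with analytic coefficients, are there as many true first integrals?

We study both questions in Poincar\'e's setting, where the Hamiltonian depends
on a small parameter. Let $n\ge2$. We work near an invariant set $\Gamma$ of
one of two types:
\begin{itemize}
\item[(E)] the origin of $\bbR^{2n}$, with actions $I_j=(p_j^2+q_j^2)/2$;
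\item[(T)] the torus $\{I=0\}$ in $\bbR^n\times\bbT^n$, with action-angle
coordinates $(I,\theta)$.
\end{itemize}
Let $H=h(I)+\eps H_1+\eps^2H_2+\cdots$ be real analytic near
$\Gamma\times\{\eps=0\}$. Put $\omega=dh$ and $\omega_0=\omega(0)$. We call
$h$ {\it nonresonant} if $m\cdot\omega_0\ne0$ for all
$m\in\bbZ^n\setminus\{0\}$, and {\it quasi-convex} if $h''(0)$ is definite on
the hyperplane $\omega_0^\perp$. A {\it formal integral} is a formal series
$F=\sum\eps^jF_j$ with $\{H,F\}=0$, whose coefficients are holomorphic on a
common complex neighborhood of $\Gamma$. Formal integrals are {\it
independent} if the exterior product of their differentials in the phase
variables is a nonzero series. Let $k$ be the maximal number of independent
formal integrals. Earlier work may be sorted by the number of integrals.

a) Complete integrability is well understood. At an equilibrium, $n$
independent commuting analytic integrals imply a convergent Birkhoff
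normalization, even for a single Hamiltonian without parameter. This is due to
R\"ussmann \cite{Ru}, Vey \cite{Vey} and Ito \cite{Ito} in the nonresonant
case. Zung \cite{Zung} proved it in general, by recasting normalization as the
construction of a torus action. For nondegenerate families of type (T), de la
Llave \cite{Ll} showed that a complete formal normalization with analytic
coefficients implies a convergent one.

b) For a typical perturbation $k=1$. This is Poincar\'e's theorem
\cite[Ch.~V]{Po}; see \cite{Ko} for its refinements.

c) Much less is known when $1<k<n$. There are upper bounds for the number of
integrals in terms of $H_1$, most recently by Gidea and Motonaga \cite{GM}.
P\'erez-Marco \cite{PM} studied the generic value of this number at an
equilibrium. Rigidity theorems for commuting systems, such as \cite{CDP},
give conditions for complete integrability. We know of no general answer to
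either question for systems which have extra integrals without being
completely integrable.

Our main result answers both questions for every $k$.

\begin{thm}\label{thm:main}
Let $h$ be nonresonant and quasi-convex, and let $\Gamma$ be of type {\rm(E)}
or {\rm(T)}. There are rational subspaces
$\Lambda_1,\dots,\Lambda_r\subset\bbR^n$ $(r\ge0)$, of dimensions $n_j\ge2$,
such that
\begin{equation}\label{eq:k}
k=n-\sum_{j=1}^r(n_j-1)
\end{equation}
and the following holds near $\Gamma\times\{0\}$.

i) $H$ has $k$ commuting real analytic first integrals $G_i=g_i(I)+O(\eps)$.
The differentials $dg_i$ are everywhere independent, with common kernel
$\bigoplus_j(\Lambda_j\cap\omega(I)^\perp)$. Every formal integral has the
form $\sum\eps^j\varphi_j(G_1,\dots,G_k)$ with holomorphic $\varphi_j$.

ii) There is a real analytic family of symplectic transformations $\Phi_\eps$,
with $\Phi_0=\mathrm{id}$, such that $H\circ\Phi_\eps$ and the
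$G_i\circ\Phi_\eps$ commute with $a\cdot I$ for all
$a\perp\Lambda_1+\dots+\Lambda_r$. Thus the system is preserved by an analytic
Hamiltonian action of a torus of dimension
$$
s=n-\dim(\Lambda_1+\dots+\Lambda_r)\ \ge\ k-r\ \ge\ 2k-n .
$$
\end{thm}

No Diophantine condition is imposed on $\omega_0$, and no genericity condition
on the perturbation or the integrals. For $k=n-1$ the theorem gives a
$\bbT^{n-2}$-action, which reduces the system to two degrees of freedom. In
particular, {\it a system with three degrees of freedom has a formal integral
independent of the energy if and only if it has an analytic circle symmetry}.

The bound $2k-n$ is attained by products of free rotators and nonintegrable
systems with two degrees of freedom. Quasi-convexity cannot be replaced by
nondegeneracy of $h''$. Both facts are shown at the end of the paper. The
parameter is essential to our proof, so Theorem \ref{thm:main} does not
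contain the theorem of \cite{Zung}, and we make no claim about integrals which
exist only for individual values of $\eps$.

The convergence part of the proof needs no convexity. It gives the following
extension of de la Llave's theorem from $n$ angles to any number of angles.

\begin{prop}\label{prop:sym}
Let $\Gamma$ be of type {\rm(T)}, and assume only that $\det h''(0)\ne0$.
Suppose that $H$ can be made independent of $s$ of the angles by a formal
composition of time-one maps of Hamiltonians $\eps^j\chi_j$, $j\ge1$, with all
$\chi_j$ holomorphic on a common neighborhood of $\Gamma$. Then the same can
be done by a symplectic transformation which is analytic near
$\Gamma\times\{0\}$.
\end{prop}

Following \cite{Zung}, we construct action functions rather than coordinates.
The formal actions have poles on certain resonant hypersurfaces. Each pole
forces all formal integrals to be invariant under a nonlinear reflection, and
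this confines the poles to the subspaces $\Lambda_j$. The actions orthogonal
to these subspaces are then free of poles. To show that they converge we prove
a maximum principle: a formal series with holomorphic coefficients is
controlled by its values on KAM tori with {\it complex} frequencies.

Section \ref{sec:prelim} sets up the formal normalization and analyzes it at a
simple resonance. Section \ref{sec:proof} proves Theorem \ref{thm:main} and
Proposition \ref{prop:sym}, assuming the maximum principle, which is proved in
Section \ref{sec:max}.

\section{Preliminaries}\label{sec:prelim}

Until the last step of Section \ref{sec:proof}, $\Gamma$ is of type (T), and
$H$ may take complex values, although $h$ stays real. Replacing $H$ by
$e^{cH}$ for a suitable real $c$, we may assume that $h''(0)$ is positive
definite. Signs are chosen so that $X_{I_j}=\partial/\partial\theta_j$.

We use $\omega$ as a coordinate on the space of actions, and write $I_x$ for
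the action of frequency $x$. Let $B\subset\bbC^n$ be a small ball of
frequencies centered at $\omega_0$, on which $\mathrm{Re}\,h''>0$, and put
$B_\bbR=B\cap\bbR^n$. Let $\bbT_\sigma=\{|\mathrm{Im}\,\theta|<\sigma\}$, and
let $\cO$ be the ring of holomorphic functions on $\bbT_\sigma$.

We will use the Remez inequality of \cite{BG}: a polynomial of degree $d$
which is bounded by $1$ on a subset of relative measure $\lambda$ of a ball in
$\bbR^N$ is bounded by $(4N/\lambda)^d$ on the ball. Together with the
Borel--Cantelli lemma it gives:
\begin{itemize}
\item[$(*)$] At almost every real, and almost every complex, point there are
$\gamma,\tau>0$ such that $|Q|\ge\gamma\,(\mathrm{height}\,Q)^{-\tau}$ for all
nonzero integer polynomials $Q$ of degree at most a given $d$.
\end{itemize}

A point $x\in\bbC^n$ is {\it Diophantine} if, for some $\gamma,\tau>0$, we
have $|m'\cdot x|\ge\gamma|m'|^{-\tau}$ for all $m'\in\bbZ^n\setminus\{0\}$.
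Put $D_l=\{l\cdot\omega=0\}$. For a primitive $m\in\bbZ^n$, a point $x\in D_m$
is {\it simple} if the same inequality holds for all $m'\notin\bbZ m$.

A {\it small divisor series} is a series
\begin{equation}\label{eq:sds}
u=\sum_{\mathbf m=(m_1,\dots,m_p)}
\frac{a_{\mathbf m}(\omega,\theta)}{(m_1\cdot\omega)\cdots(m_p\cdot\omega)},
\qquad m_i\in\bbZ^n\setminus\{0\},
\end{equation}
where $p$ depends on $u$, and the $a_{\mathbf m}$ are holomorphic on
$B\times\bbT_\sigma$ and decay faster than any power of $|\mathbf m|$ on
compact subsets. This class contains the holomorphic functions. It is stable
under sums, products, termwise derivatives, averaging in $\theta$, and
inversion of $\omega\cdot\partial_\theta$ on series of zero average.

Expanding (\ref{eq:sds}) term by term at a Diophantine point $x$ gives an
element of $R_x=\cO[[I-I_x]]$. At a simple point $x\in D_m$ it gives an
element of $R_x[1/(m\cdot\omega)]$, and we say that $u$ {\it has a pole at}
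$x$ if this element is not in $R_x$. A series in $\eps$ has a pole if one of
its coefficients does.

The use of Privalov's theorem in the next lemma is borrowed from
\cite{MS,CMS}.

\begin{lemma}\label{lem:unique}
i) If $u=0$ almost everywhere in $B$, then its expansions at all Diophantine
and simple points vanish.

ii) If $u$ vanishes on a subset of $B_\bbR$ of positive measure, then $u=0$
almost everywhere in $B$.
\end{lemma}

\begin{proof}
Fix $\theta$.

i) After multiplying by a power of $m\cdot\omega$, we may assume that no
denominator vanishes at the point $x$. Consider the ball of small radius
$\rho$ about $x$. In the terms with $|\mathbf m|\le\rho^{-1/(2\tau+2)}$ we have
$|m_i\cdot\omega|\ge\gamma|m_i|^{-\tau}/2$ on this ball. So their sum differs
from its Taylor polynomial of degree $N$ by $O(\rho^{N+1})$. The remaining
terms contribute $O(\rho^\infty)$ to each Taylor coefficient. They also
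contribute $O(\rho^\infty)$ to the value of $u$ at the points where
$|m'\cdot\omega|\ge c\rho|m'|^{-n}$ for all $m'$, and for small $c$ these
points fill half of the ball. Hence the first nonzero homogeneous part of the
expansion would be $O(\rho)$ on half of the unit ball for every $\rho$, which
is impossible.

ii) Take a line $b+zv$ with $b,v$ real and $v$ Diophantine. Since
$|m\cdot(b+zv)|\ge|m\cdot v|\,|\mathrm{Im}\,z|$, the function $u$ is
holomorphic on the two half-discs $\pm\mathrm{Im}\,z>0$ cut out by $B$. If $x$
is a real Diophantine point of the line, then
$|m\cdot(x+zv)|\ge|m\cdot x|\,|\mathrm{Im}\,z|/|z|$, so $u$ has nontangential
limit $u(x)$ at $x$. By Privalov's theorem, a holomorphic function with zero
nontangential limits on a boundary set of positive length vanishes. So if the
line meets the real zero set in positive length, then $u=0$ on both half-discs
and at all real Diophantine points of the line.

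By Fubini's theorem this applies to almost every real line through almost
every point of the zero set. The zero set therefore has full measure in
$B_\bbR$. The argument now applies to almost every real line meeting $B_\bbR$,
and the complexifications of these lines cover almost all of $B$.
\end{proof}

Let $\cB$ be the Poisson algebra of small divisor series, modulo equality
almost everywhere, and $\cB_0$ the subalgebra of those independent of
$\theta$. By Lemma \ref{lem:unique}, expansions and derivatives are well
defined on $\cB$, the ring $\cB_0$ is an integral domain, and restriction to a
smaller concentric ball is injective.

The Laurent coefficients of (\ref{eq:sds}) in the variable $m\cdot\omega$ are
small divisor series on the ball $B\cap D_m$, for the lattice $\bbZ^n/\bbZ m$.
Applying the lemma to them, we get:
\begin{itemize}
\item[$(**)$] If $u$ has a pole at one simple point of $D_m$, then it has a
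pole at almost every point of $B_\bbR\cap D_m$.
\end{itemize}

Let $\ell=\{b+zv\}$ be a complex line, and put $z_m=-(m\cdot b)/(m\cdot v)$.
We call $\ell$ {\it good} if $v$ is Diophantine and, for some $\gamma,\tau>0$,
$$
|z_m-z_{m'}|\ge\gamma(|m||m'|)^{-\tau}
$$
whenever $b+z_mv\in B$ and $m'$ is not proportional to $m$. All the points
$\ell\cap D_m$ which lie in $B$ are then simple. Up to sign, the numerator of
$z_m-z_{m'}$ is
\begin{equation}\label{eq:wedge}
Q_{m,m'}(b,v)=(m\cdot b)(m'\cdot v)-(m'\cdot b)(m\cdot v).
\end{equation}
So by $(*)$ almost every complex line is good.

\begin{lemma}\label{lem:remove}
i) If $\ell$ is good and $u\in\cB$ has no pole on $\ell$, then the restriction
of $u$ to $\ell\cap B$ is given by a holomorphic function. Its Taylor series
at Diophantine and simple points are the restrictions of the expansions of
$u$.

ii) If $u\in\cB$ has no pole at any simple point, then $u$ is holomorphic on
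$B\times\bbT_\sigma$.
\end{lemma}

\begin{proof}
We let $\theta$ range over a compact subset of $\bbT_\sigma$.

i) Fix a relatively compact disc in $\ell\cap B$. Each term of (\ref{eq:sds})
has at most $p$ poles on $\ell$. Write it as the sum of its principal parts at
the poles in the disc and a holomorphic remainder. Because $\ell$ is good, the
coefficients of these principal parts decay rapidly in $\mathbf m$. So do the
remainders on any smaller disc: estimate each of them on an intermediate
circle at distance at least $c/p$ from its poles. We may therefore sum the
remainders and group the principal parts by poles. Each group sums to zero by
hypothesis.

ii) For almost every $x\in B$, almost every line through $x$ is good. Let
$\sum u_d$ be the expansion of $u$ at such an $x$ into homogeneous polynomials
in $\omega-x$, and let $R=\mathrm{dist}(x,\partial B)$. By i), there is $C$
such that $|u_d(v)|\le C(2/R)^d$ for all $d$, for $v$ in half of the unit
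ball. By the Remez inequality, $\sum u_d$ converges on the ball of radius
$c_nR$ about $x$, where $c_n$ depends only on $n$. By i), its sum equals $u$
almost everywhere there. These balls cover $B$.
\end{proof}

Classical perturbation theory can be carried out in $\cB[[\eps]]$. Removing
the angles order by order, with generators $\eps^j\chi_j$ of zero average,
gives a Poisson automorphism $\cA$ and a series $\hat h=h+O(\eps)$ in
$\cB_0[[\eps]]$ such that $H=\cA(\hat h)$. Put
$$
P=\cA(I),\qquad \hat\omega=\cA(d\hat h),\qquad X(t)=\sum_a t_aX_{P_a}.
$$
The $P_a$ are the {\it formal actions}, and $X_H=X(\hat\omega)$.

A series which commutes with $\hat h$ is independent of $\theta$, since the
first coefficient of its oscillating part would commute with $h$. Hence every
formal integral defined on $B\times\bbT_\sigma$ is $F=\cA(\hat F)$ with
$\hat F\in\cB_0[[\eps]]$. In particular formal integrals commute with each
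other and with $P$.

The same argument shows that two normalizations differ by the time-one map of
a Hamiltonian independent of $\theta$. So they give the same $\hat h$, and
they agree on series independent of $\theta$. This also holds for
normalizations with coefficients in $R_x[1/(m\cdot\omega)]$.

\begin{prop}\label{prop:local}
Let $x$ be a simple point of $D_m$, and let $J$ be a basis of the linear
functions $a\cdot I$ with $a\cdot m=0$. Let $F$ be a formal integral.

i) If $a\cdot m=0$, then $a\cdot P$ has no pole at $x$.

ii) If $P$ has no pole at $x$, then neither do $\hat h$, $\hat\omega$ and
$\hat F$.

iii) If $P$ has a pole at $x$, then $\hat F=\varphi(\hat h,J,\eps)$ at $x$,
for a formal power series $\varphi$ centered at $(h(I_x),J(I_x),0)$.
\end{prop}

\begin{proof}
Choose linear action-angle coordinates in which $I=(p,J)$ and $p$ is conjugate
to $q=m\cdot\theta$. Then $\partial_ph=m\cdot\omega$ and $\partial_p^2h\ne0$.
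Since $x$ is simple, all Fourier modes outside $\bbZ m$ can be removed with
generators in $R_x$. Dividing the remaining oscillating terms by $\partial_ph$
with remainder, we can also remove their dependence on $p$. We obtain an
automorphism $\cA_1$ of $R_x[[\eps]]$ with $H=\cA_1(H')$, where
$$
H'=Z(p,J,\eps)+V(q,J,\eps),
$$
and $V=O(\eps)$ has zero average. The normalization can be completed over
$R_x[1/\partial_ph]$ with generators whose only angle is $q$. These commute
with $J$, which proves i). If $V=0$, then $\cA_1$ is already a normalization,
and $P,\hat h,\hat\omega,\hat F$ have no pole.

Suppose that $V\ne0$. We claim that any $F'\in R_x[[\eps]]$ which commutes
with $H'$ is a power series in $(H',J,\eps)$. By the lowest order argument
used above, the only angle in $F'$ is $q$. The formal Morse lemma gives a
coordinate $y$, replacing $p$, such that $Z=Z_0(J,\eps)+y^2$. Put $E=y^2+V$.
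We can write uniquely
$$
F'=F^+(E,q,J,\eps)+yF^-(E,q,J,\eps).
$$
Commutation with $H'$ means that $F'$ is killed by
$2y\,\partial_q-V_q\,\partial_y$. With $\partial_q$ now taken at fixed $E$,
this reads
$$
\partial_qF^+=0,\qquad 2(E-V)\,\partial_qF^-=V_qF^- .
$$
Thus $(E-V)(F^-)^2$ is independent of $q$. As an element of the factorial ring
of power series in $(E,J,\eps)$, it is divisible by $E-V(q,J,\eps)$ for every
value of $q$. These are infinitely many non-associate primes, so $F^-=0$. The
claim follows.

Applied to $F'=\cA_1^{-1}F$, the claim gives the formula in iii). It also
shows that $P$ has a pole. Otherwise we could apply it to $\cA_1^{-1}\cA(p)$,
and at $\eps=0$ we would find that $p$ is a power series in $(h,J)$,
contradicting $\partial_ph(I_x)=0$. So $P$ has a pole exactly when $V\ne0$,
and ii) and iii) are proved.
\end{proof}

\section{Local torus actions for partially integrable systems}
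\label{sec:proof}

{\bf \emph{Proof of Theorem \ref{thm:main}}}. Call a primitive vector $m$ {\it
active} if $P$ has a pole at some simple point of $B\cap D_m$. By $(**)$, it
stays active when $B$ and $\sigma$ are decreased, as long as $D_m$ meets $B$.
Real subspaces of $\bbR^n$ will be complexified without change of notation.

\medskip
{\it Step 1. Dependence along a subspace.}
In this step $\mathfrak h$ denotes either $h$, over the ring $\bbC[[I-I_x]]$,
or $\hat h$, over $\cB_0[[\eps]]$. Let $\Lambda$ be a subspace containing a
vector $e$ such that $e\cdot\omega$ does not vanish on $B$. We say that $g$ is
{\it $\Lambda$-dependent} (for $\mathfrak h$) if $dg=\mu\,d\mathfrak h$ on
$\Lambda$ for some multiplier $\mu$ in the ring. Equivalently,
$d\mathfrak h\wedge dg=0$ on $\Lambda$.

Let $\Delta_\Lambda$ be the module of $\Lambda$-valued vector fields on the
space of actions which kill $\mathfrak h$. We call $\Lambda,\Lambda'$ {\it
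orthogonal} if $\mathfrak h''(u,u')=0$ for all $u\in\Delta_\Lambda$ and
$u'\in\Delta_{\Lambda'}$. For $h$ this is an analytic identity, so it does not
depend on $x$.

For $u\in\Delta_\Lambda$ and $u'\in\Delta_{\Lambda'}$, the derivative
$\partial_uu'$ is $\Lambda'$-valued and
$d\mathfrak h(\partial_uu')=-\mathfrak h''(u,u')$. Since
$[u,u']=\partial_uu'-\partial_{u'}u$, this has two consequences.

(D1) If $g$ is $\Lambda$-dependent and $\Lambda'$-dependent, with multipliers
$\mu$ and $\mu'$, then $0=dg([u,u'])=(\mu-\mu')\mathfrak h''(u,u')$. So if
$\Lambda,\Lambda'$ are not orthogonal, $g$ is $(\Lambda+\Lambda')$-dependent.

(D2) For pairwise orthogonal subspaces, the sum of the modules
$\Delta_\Lambda$ is closed under the Lie bracket.

To {\it merge} a finite family of subspaces means to replace two
non-orthogonal members by their sum, repeatedly, until all members are
pairwise orthogonal. By (D1), a function which is dependent along every member
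remains so after merging.

Next we define the reflections. Let $l_*\ne0$ be real and let
$x\in B\cap D_{l_*}$. For $(I,l)$ near $(I_x,l_*)$, the equation
$(h(I+\lambda l)-h(I))/\lambda=0$ has a unique small solution $\lambda(I,l)$,
because $h''(l_*,l_*)\ne0$. It is holomorphic and equals $l\cdot\omega$ times
a unit. The map $\iota_l(I)=I+\lambda(I,l)\,l$ is an involution which
preserves $h$ and fixes $D_l$ pointwise. Note that $\iota_m$ preserves the
functions $J$ of Proposition \ref{prop:local}.

The following lemma is a formal analogue of Segre's theorem, according to
which the centers of non-birational projection of a projective variety form a
finite union of linear spaces; see \cite{CC}.

\begin{lemma}\label{lem:segre}
Let $x\in B\cap D_m$, and let $l(t)$, $t\in(\bbC^d,0)$, be a holomorphic germ
with $l(0)=m$ whose values span $\Lambda$. If $\psi\in\bbC[[I-I_x]]$ satisfies
$\psi\circ\iota_{l(t)}=\psi$ in $\bbC[[I-I_x,t]]$, then $dh\wedge d\psi=0$ on
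$\Lambda$.
\end{lemma}

\begin{proof}
Work in the field of fractions of $\bbC[[I-I_x,t]]$. Put
$\mu=\partial_l\psi/\partial_lh$ and $\eta=d\psi-\mu\,dh$, so that
$\eta(l)=0$. Let $l_a=\partial l/\partial t_a$. Differentiate the invariance
of $h$ and $\psi$ with respect to $t_a$, and then compose with $\iota_{l(t)}$.
This shows that $dh$ and $d\psi$ both kill a vector $c\,l+c'l_a$ with
$c'\ne0$. Hence $\eta(l_a)=0$. Differentiating $\eta(l)=0$ now gives
$\partial\mu/\partial t_a=0$. So $\eta$ is independent of $t$ and kills every
$l(t)$.
\end{proof}

{\it Step 2. The subspaces $\Lambda_j$.}
Regard active vectors as points of $\bbC P^{n-1}$. The real directions
orthogonal to $\omega_0$ form a compact set $\mathcal E$, which contains no
rational point. For $l_0\in\mathcal E$, consider the ideal of holomorphic
germs at $l_0$ which vanish at all active points near $l_0$. We call the
irreducible components $S$ of its zero germ {\it branches with center} $l_0$.

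The branches with center $l_0$ contain all active points near $l_0$. A germ
which vanishes at the active points of a branch $S$ vanishes on $S$: multiply
it by a germ which vanishes on the other branches but not on $S$. Consequently
$S$ has active smooth points arbitrarily close to $l_0$. Moreover its linear
span $\Lambda_S$ is spanned by active vectors, so it is rational. It contains
$l_0$, so it has dimension at least $2$.

By compactness, finitely many branches contain all active points near
$\mathcal E$. Fix such a family. If $D_m$ meets a small ball $B$, then $m$ is
close to $\mathcal E$. So after decreasing $B$, every active vector lies in
some $\Lambda_S$, and every $\Lambda_S$ contains an integer vector $e$ such
that $e\cdot\omega$ does not vanish on $B$.

Merge the $\Lambda_S$ for $h$, and call the result $L_1,\dots,L_{r'}$. Then
merge the $L_i$ for $\hat h$, and call the result $\Lambda_1,\dots,\Lambda_r$.
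Both families are pairwise orthogonal for $h$. Since $h''(0)>0$, after
decreasing $B$ again the sums
$$
\bigoplus_i(L_i\cap x^\perp)\qquad\text{and}\qquad
\Delta(x)=\bigoplus_j(\Lambda_j\cap x^\perp)
$$
are direct for all $x\in B$. For now we {\it define} $k$ by (\ref{eq:k}).

\medskip
{\it Step 3. For every formal integral $F$, the series $\hat F$ is
$\Lambda_j$-dependent for $\hat h$.}
Decrease $B$ and $\sigma$ so that $F$ is defined on $B\times\bbT_\sigma$. By
(D1) it suffices to treat each $L_i$, say $L=L_1$. Suppose, to the contrary,
that
$$
\alpha=(d\hat h\wedge d\hat F)|_L=\eps^j\alpha_j+\cdots,\qquad\alpha_j\ne0 .
$$

a) {\it Let $m\in L$, and let $P$ have a pole at a simple point $x\in D_m$.
Then the expansion of $\alpha_j$ at $x$ is $(dh\wedge d\psi)|_L$, for a power
series $\psi$ invariant under $\iota_m$.}

Write $\hat F=\varphi(\hat h,J,\eps)$ by Proposition \ref{prop:local}, and let
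$\zeta=(\partial_J\varphi\cdot dJ)|_L$. Then
$\alpha=d\hat h\wedge\zeta(\hat h,J,\eps)$. As $\zeta$ kills $m$, we get
$\alpha(m,\cdot)=\partial_m\hat h\;\zeta(\hat h,J,\eps)$. Now
$\partial_m\hat h=m\cdot\omega+O(\eps)$, and $h,J$ are functionally
independent. Hence $\zeta=O(\eps^j)$. We may take $\psi=\varphi_j(h,J)$, where
$\varphi_j$ is the coefficient of $\eps^j$ in $\varphi$.

In particular $\alpha_j$ has no pole at such a point. It has no pole on $D_m$
for inactive $m$ either, by Proposition \ref{prop:local} ii). It might have
poles coming from the other $L_i$, so we restrict it to lines which avoid
them.

\smallskip
b) {\it Choice of lines.} Put $\Delta'(x)=\bigoplus_{i\ge2}(L_i\cap x^\perp)$.
Let $\mathcal V$ be the vector bundle of real pairs $(b,v)$ with $b\in B_\bbR$
and $v\perp\Delta'(b)$. On the line $\ell=\{b+zv\}$, the restriction of
$\omega$ to each $L_i$, $i\ge2$, stays proportional to that of $b$. So
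$\Delta'$ is constant on $\ell\cap B$. If $b$ is nonresonant, then
$\ell\cap B$ meets no $D_m$ with $m\in L_i$, $i\ge2$.

The centers $l_0$ of the branches which were merged into $L$ lie in
$L\cap\omega_0^\perp$, hence outside $\Delta'(\omega_0)$. Choose
$(\omega_0,v_0)\in\mathcal V$ with $l_0\cdot v_0\ne0$ for all these centers.
For $(b,v)\in\mathcal V$ near $(\omega_0,v_0)$, the line $\ell$ meets each
$D_{l_0}$ transversally inside $B$.

We claim that almost all of these lines are good. By Cramer's rule,
$\mathcal V$ is parametrized near $\omega_0$ by $v=\sum y_av_a(b)$, where the
$v_a$ are integer polynomials. Then $m\cdot v$ and the functions $Q_{m,m'}$ of
(\ref{eq:wedge}) are integer polynomials in $(b,y)$, of bounded degree and of
height $O(|m|)$ and $O(|m||m'|)$ respectively. The polynomial $m\cdot v$ is
nonzero, because $m\notin\omega_0^\perp$.

By $(*)$, it remains to consider non-proportional $m,m'$ for which
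$Q_{m,m'}\equiv0$ on $\mathcal V$, and to show that the common point $x$ of
$\ell,D_m,D_{m'}$ is not in $B$. For such a pair,
$(m\cdot\omega)m'-(m'\cdot\omega)m$ is a section of $\Delta'$ over $B$. If
$x\in B$, this section vanishes at $x$, so its derivative at $x$ takes values
in $\Delta'(x)$. Thus $m\in\Delta'(x)=\Delta'(b)\subset b^\perp$, which is
false for nonresonant $b$. The claim is proved.

For fixed $m$, the map $(b,v)\mapsto\ell\cap D_m$ is a submersion to
$B_\bbR\cap D_m$ wherever it takes values there, since $b$ can be moved along
$\ell$ within $\mathcal V$. So by $(**)$, for almost every $(b,v)$, the series
$P$ has a pole at every point of $\ell\cap B\cap D_m$ with $m$ active.

Fix $(b,v)$ with all these properties and with $b$ Diophantine. By a),
$\alpha_j$ has no pole on $\ell$. By Lemma \ref{lem:remove} i), $\alpha_j$ and
all its partial derivatives are holomorphic on the disc $\ell\cap B$.

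\smallskip
c) {\it Vanishing of $\alpha_j$.} Let $S$ be one of the branches merged into
$L$, with center $l_0$. For $l\in L$ near $l_0$ put $x(l)=\ell\cap D_l$. The
reflection $\iota_l$ fixes $x(l)$ and preserves the affine subspaces parallel
to $L$. So the formal germ $\iota_l^*\alpha_j-\alpha_j$ at $x(l)$ is defined.
By b), each of its Taylor coefficients is holomorphic in $l$, on a fixed
neighborhood of $l_0$. By a), these coefficients vanish at active points.
Therefore they all vanish on $S$ near $l_0$.

Take an active smooth point $m$ of $S$ near $l_0$ and a local parametrization
$l(t)$ of $S$ with $l(0)=m$. Since $S$ is irreducible, the $l(t)$ span
$\Lambda_S$. Let $\psi$ be given by a) at $x=x(m)$, and put
$\psi^*=\psi\circ\iota_{l(t)}-\psi$. We have just shown that
$dh\wedge d\psi^*=0$ on $L$. Hence $\psi^*$ is killed by the vector field
\begin{equation}\label{eq:u}
u=m-\frac{m\cdot\omega}{e\cdot\omega}\,e,\qquad e\in L .
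\end{equation}
Moreover $\psi^*$ vanishes on the hypersurface $l(t)\cdot\omega=0$, which is
transversal to $u$ because $h''(m,m)\ne0$. So $\psi^*=0$.

By Lemma \ref{lem:segre}, the restriction of $\alpha_j$ to $\Lambda_S$
vanishes to infinite order at $x$. By b), it then does so along all of
$\ell\cap B$. This holds for every branch merged into $L$. So the series
$\psi$ is $\Lambda_S$-dependent for all of them, and by (D1) it is
$L$-dependent. Thus $\alpha_j$ vanishes to infinite order at $x$, hence on
$\ell\cap B$, and in particular at $b$. This holds for almost every real $b$
near $\omega_0$. By Lemma \ref{lem:unique}, $\alpha_j=0$, a contradiction.

\medskip
{\it Step 4. Objects without poles.}
Let $a\perp\Lambda_1+\dots+\Lambda_r$. Every active $m$ satisfies
$a\cdot m=0$. By Proposition \ref{prop:local} i) and Lemma \ref{lem:remove}
ii), the series $a\cdot P$ has holomorphic coefficients.

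After renumbering the coordinates and decreasing $B$, the annihilator of
$\Delta(x)$ has a basis $t^1(x),\dots,t^k(x)$, rational in $x$ and holomorphic
on $B$, whose first $k$ components form the identity matrix. Let $\cN$ be the
$\cB[[\eps]]$-module spanned by the vector fields $X(t^i(\hat\omega))$. It has
a unique basis $Y_1,\dots,Y_k$ with $d\theta_{i'}(Y_i)=\delta_{ii'}$ for
$i,i'\le k$. We claim that the $Y_i$ have no poles, and hence have holomorphic
coefficients.

Let $x$ be a simple point of $D_m$. If $m$ is inactive, the claim at $x$
follows from Proposition \ref{prop:local} ii). Otherwise $m$ lies in some
$\Lambda_j$, say $\Lambda_1$. For $j\ge2$ choose $e_j\in\Lambda_j$ such that
$e_j\cdot\omega$ does not vanish on $B$. For $l\in\Lambda_j$ put
$\varrho_{j,l}=\partial_l\hat h/\partial_{e_j}\hat h$. If
$u\in\Delta_{\Lambda_1}$, then orthogonality gives
$$
\partial_u\varrho_{j,l}
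=\hat h''(u,\,l-\varrho_{j,l}e_j)/\partial_{e_j}\hat h=0 .
$$
So $\varrho_{j,l}$ is $\Lambda_1$-dependent. Hence the differential of
$\cA(\varrho_{j,l})$ is a combination of $dH$ and the $d(a\cdot P)$ with
$a\perp\Lambda_1$.

These forms have no pole at $x$. For $a$ in a basis of $\Lambda_1^\perp$ they
are independent at $x$ when $\eps=0$. So they kill a formal vector field
without pole whose term of order $\eps^0$ is the field (\ref{eq:u}), now with
$e\in\Lambda_1$. This formal field kills $\cA(\varrho_{j,l})$. If some
coefficient of $\cA(\varrho_{j,l})$ had a pole, then the derivative along
(\ref{eq:u}) of the first such coefficient would have none. This is
impossible, because (\ref{eq:u}) is transversal to $D_m$. So
$\cA(\varrho_{j,l})$ has no pole at $x$.

Now $\cN$ is spanned by $X_H$ and the fields $X(a)$, where $a$ takes values in
$\Lambda_1^\perp$ and solves
$$
a\cdot\bigl(l-\cA(\varrho_{j,l})\,e_j\bigr)=0
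$$
for $j\ge2$ and $l$ in a basis of $\Lambda_j$ modulo $e_j$. These equations
have no pole. They are independent at $x$ when $\eps=0$, because the sum
$\Delta(x)$ is direct. So at $x$ the module $\cN$ has $k$ generators without
pole, which for $\eps=0$ reduce at $x$ to a basis of the annihilator of
$\Delta(x)$. Their matrix of values under $d\theta_1,\dots,d\theta_k$ is
invertible over $R_x[[\eps]]$. The claim follows.

\medskip
{\it Step 5. Convergence.}
Let $K(\theta,\eps)$ be a holomorphic family of invariant tori with a fixed
Diophantine frequency $x\in B$, that is,
\begin{equation}\label{eq:K}
X_H\circ K=\partial_\theta K\cdot x,\qquad K(\theta,0)=(I_x,\theta).
\end{equation}
We can substitute $K$ into expansions at $x$. In the formal canonical
coordinates $P$ and $\Theta=\cA(\theta)$, equation (\ref{eq:K}) becomes
$$
x\cdot\partial_\theta(P\circ K)=0,\qquad
x\cdot\partial_\theta(\Theta\circ K)=\hat\omega\circ K .
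$$
The first equation shows that $P\circ K$, and so $\hat\omega\circ K$, is
independent of $\theta$. Averaging the second gives $\hat\omega\circ K=x$, and
then $\Theta\circ K-\theta$ is independent of $\theta$. Therefore
$X(t)\circ K=\partial_\theta K\cdot t$ for every constant vector $t$.

In particular, $Y_i\circ K$ is the normalized basis of the span of the vectors
$\partial_\theta K\cdot t^i(x)$. So if $K$ is close enough in $C^1$ to
$\theta\mapsto(0,\theta)$, the series $X(a)\circ K$ and $Y_i\circ K$ converge
on the $\eps$-disc of $K$, with bounds independent of $K$. By Step 4 and Lemma
\ref{lem:max} below, the fields $Y_i$, and the fields $X(a)$ with
$a\perp\sum\Lambda_j$, converge near $\Gamma\times\{0\}$.

\medskip
{\it Step 6. The integrals and the torus action.}
The $Y_i$ span an analytic isotropic distribution which contains $X_H$. Let
$\mathcal C$ be its symplectic orthogonal, of codimension $k$. In the
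coordinates $(P,\Theta)$ it is spanned by the $\partial/\partial\Theta_a$ and
the modules $\Delta_{\Lambda_j}$. By (D2) it is integrable. For $\eps=0$, the
torus $\Gamma$ lies in a leaf.

Let $G_1,\dots,G_k$ be the first integrals of $\mathcal C$ which equal
$I_1,\dots,I_k$ on the transversal $\{I_{k+1}=\dots=I_n=0,\ \theta=0\}$. They
are holomorphic for small $I,\eps$ and for $\theta$ near a large real cube.
Expand them at $I=I_x$, $\eps=0$, for a Diophantine $x$ near $\omega_0$. The
expansions are independent of $\Theta$, so they are series in $(P,\eps)$, and
thus periodic in $\theta$. By analytic continuation the $G_i$ are periodic. So
they are analytic first integrals of $H$ near $\Gamma$. Their terms $g_i(I)$
of order zero are real, and the $dg_i$ have common kernel $\Delta$.

By Step 3, the term of order zero of any formal integral $F$ is constant along
$\Delta$, so it equals $\varphi_0(g_1,\dots,g_k)$. Repeat the argument with
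$(F-\varphi_0(G))/\eps$, and so on. This gives $F=\sum\eps^j\varphi_j(G)$. In
particular the number $k$ defined by (\ref{eq:k}) is the maximal number of
independent formal integrals. If $H$ is real, we replace the $G_i$ by their
real parts. This proves i) in case (T).

Let $a\in\bbZ^n$ be orthogonal to $\sum\Lambda_j$. Since $X(a)$ converges, so
does $a\cdot P$, up to an additive series in $\eps$ alone. The flow of $X(a)$
is formally $2\pi$-periodic along a Diophantine torus, hence
$2\pi$-periodic. These flows commute and preserve $H$ and the $G_i$. So they
define a Hamiltonian $\bbT^s$-action $A_\eps$, where $A_0$ acts by
translations.

Any formal integral $F=a\cdot I+O(\eps)$ with a $2\pi$-periodic flow has
$d\hat F=a$, so that $X_F=X(a)$. If $H$ is real, we apply this to the
conjugate of $a\cdot P$ and find that $A_\eps$ is real.

We finish as in \cite[Section 2]{Zung}. The average of
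$A_0(-t)\circ A_\eps(t)$ over $t\in\bbT^s$ is an analytic map, equal to the
identity for $\eps=0$, which conjugates $A_\eps$ to $A_0$. It changes the
symplectic form by an exact $A_0$-invariant form of size $O(\eps)$. Moser's
path method, with an invariant primitive, removes this change equivariantly.
This gives $\Phi_\eps$. Finally $s\ge n-\sum n_j=k-r$, and
$r\le\sum(n_j-1)=n-k$. This proves ii) in case (T).

\medskip
{\it Step 7. Equilibria.}
In case (E), use the complex linear coordinates $\xi_j,\eta_j$ in which
$I_j=\xi_j\eta_j$. For small $R>0$, the formulas $\xi_j=Re^{i\theta_j}$,
$\eta_j=I_j/\xi_j$ define holomorphic action-angle coordinates near the torus
$\{|\xi_j|=R,\ \eta=0\}$. In these coordinates $H$ is a complex-valued family
of type (T), with the same $h$. So Steps 1--6 apply. The normalization,
written as a Laurent series in $\xi$, does not depend on $R$. Thus the same
$\Lambda_j$ serve for all small $R$.

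We claim that any analytic integral $F=\sum\eps^jF_j$ near this torus extends
to a neighborhood of the origin. Write $F_j=\sum_m\xi^mf_{j,m}(I)$. In the
variables $(\xi,\eta)$, it has no negative powers of $\xi$ exactly when each
$f_{j,m}$ is divisible by $\prod_aI_a^{\max(0,-m_a)}$. Suppose that this holds
for $F_0,\dots,F_{j-1}$. Then it holds for
$\{h,F_j\}=-\sum_{j'<j}\{H_{j-j'},F_{j'}\}$, whose coefficients are
$i(m\cdot\omega(I))f_{j,m}$. Since $m\cdot\omega_0\ne0$ for $m\ne0$, it holds
for $F_j$. So the Laurent series of $F$ is a power series, and it converges for
$|\xi_j|\le R$ and small $\eta,\eps$.

Thus the $G_i$ and the periodic Hamiltonians $a\cdot P$ are analytic near the
origin. The description of formal integrals and the reality statements follow
as in Step 6, using a smaller $R$ when needed. The averaging and Moser's
method are then applied at the fixed point. Theorem \ref{thm:main} is proved.
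\hfill$\square$

\medskip
{\bf \emph{Proof of Proposition \ref{prop:sym}}}. The construction of $\cB$
and $P$ only requires $\det h''(0)\ne0$. Complete the given transformation to
a normalization, with generators independent of the $s$ angles already
removed. The corresponding $s$ formal actions then have holomorphic
coefficients. Their vector fields converge by the argument of Step 5, and the
second half of Step 6 gives the required transformation. \hfill$\square$

\section{A maximum principle for complex KAM tori}\label{sec:max}

It remains to prove the lemma used in Step 5. Here $\Gamma$ is of type (T),
$H=h(I)+O(\eps)$ is holomorphic near $\Gamma\times\{0\}$, and
$\det h''(0)\ne0$.

\begin{lemma}\label{lem:max}
For every complex neighborhood $W$ of $\Gamma$ and every $\delta>0$, there are
$\eps_0,\sigma'>0$ and a complex neighborhood $W'$ of $\Gamma$ with the
following property.

Let $\mathcal K$ be the set of holomorphic maps
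$K:\bbT_{\sigma'}\times\{|\eps|<2\eps_0\}\to W$ which satisfy
{\rm(\ref{eq:K})} for some Diophantine $x\in\bbC^n$, and which for every
$\eps$ are $\delta$-close in $C^1$ to $\theta\mapsto(0,\theta)$. Let
$u=\sum\eps^ju_j$ be a formal series with coefficients holomorphic on $W$.
Suppose that, for all $K\in\mathcal K$ and all $\theta$, the series
$u(K(\theta,\eps),\eps)$ converges for $|\eps|<2\eps_0$ to a function bounded
by $M$. Then $\sum_j|u_j|\eps_0^j\le4M$ on $W'$.
\end{lemma}

\begin{proof}
We run Arnold's iteration \cite{Ar}, but we choose the frequency during the
iteration, moving it at each step towards larger values of $u$. Circles which
avoid the small divisors go back to Borel's work on monogenic functions; for
domains with resonant holes in KAM theory see also \cite{Kr}.

Fix $N$. On $\bbC[\eps]/(\eps^{N+1})$ we use the submultiplicative norm
$\|\sum a_j\eps^j\|=\sum_{j\le N}|a_j|\eps_0^j$. A function bounded by $M$ on
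$|\eps|<2\eps_0$ has norm at most $2M$.

Choose $\sigma_0$ such that $H$ is holomorphic near
$\{0\}\times\overline{\bbT}_{\sigma_0}\times\{0\}$ and $W$ contains
$\{0\}\times\overline{\bbT}_{\sigma_0}$. Put
$$
\tau=2n+1,\quad\kappa=\frac1{8(\tau+1)},\quad
\rho_{\nu+1}=\rho_\nu^{3/2},\quad
\sigma_{\nu+1}=\sigma_\nu-3\rho_\nu^{\kappa/2}.
$$
The number $\rho_0$ will be small, depending only on $H,W,\delta$; in
particular $\sigma_\nu>3\sigma_0/4$ for all $\nu$. The constants $c,C$ below
do not depend on $\rho_0,\nu,N,u$. Take $\sigma'=\sigma_0/2$ and
$W'=\{|I|<\rho_0\}\times\bbT_{\sigma_0/4}$. Choose $\eps_0$ so that
$|H-h|\le\rho_0^{20}$ on $\{|I|<2\rho_0\}\times\bbT_{\sigma_0}$ for
$|\eps|<2\eps_0$.

Let $(I_*,\theta_0)\in W'$. We construct points $\theta_\nu$ and symplectic
embeddings $\Psi_\nu:\{|I|<\rho_\nu\}\times\bbT_{\sigma_\nu}\to W$. They
depend holomorphically on $\eps$ for $|\eps|<2\eps_0$, are translations in $I$
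for $\eps=0$, and satisfy
\begin{equation}\label{eq:ind}
H\circ\Psi_\nu=h_\nu(I,\eps)+f_\nu,\quad |f_\nu|\le\rho_\nu^{20},\quad
f_\nu|_{\eps=0}=0,\quad dh_\nu(0,\eps)=x_\nu,
\end{equation}
with $x_\nu$ independent of $\eps$. The Hessian $h_\nu''$ and the Jacobian
$D\Psi_\nu$ will change by less than $\rho_\nu$ at step $\nu$. So they remain
$C\rho_0$-close to $h''(0)$ and to the identity. Put
$$
M_\nu=\|u(\Psi_\nu(0,\theta_\nu,\eps),\eps)\| .
$$
We will arrange that
\begin{equation}\label{eq:mono}
M_\nu\le(1-\rho_\nu)^{-2n}M_{\nu+1}.
\end{equation}
We start with the translation by $I_*$ as $\Psi_0$, so that
$M_0=\sum_{j\le N}|u_j(I_*,\theta_0)|\eps_0^j$. Suppose that stage $\nu$ has
been reached, and write $\rho=\rho_\nu$.

\smallskip
{\it Step 1. Moving the frequency.} For $|y-x_\nu|\le c\rho$, the equation
$dh_\nu(I,\eps)=y$ has a unique solution $I(y,\eps)$ with $|I|<\rho/2$, and it
is holomorphic. Fix once and for all a real unit vector $v$ with
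$|m\cdot v|\ge c|m|^{-n}$. On the circle $y=x_\nu+zv$, $|z|=t$, we have
$$
|m\cdot y|\ge|m\cdot v|\,\bigl|\,t-|z_m|\,\bigr|,\qquad
z_m=-\frac{m\cdot x_\nu}{m\cdot v}.
$$
For small $c'$, the intervals of length $c'\rho|m|^{-n-1}$ centered at the
$|z_m|$ do not cover $(0,c\rho)$. Choose $t$ outside all of them. Then, after
decreasing $c$, on the whole circle
\begin{equation}\label{eq:dio}
|m\cdot y|\ge c\rho|m|^{-\tau}\qquad\text{for all }m\ne0 .
\end{equation}
The $N$-jet in $\eps$ of $u\circ\Psi_\nu(I(x_\nu+zv,\eps),\theta_\nu,\eps)$ is
a holomorphic vector-valued function of $z$. By the maximum principle there is
a point $y_\nu$ on the circle at which its norm is at least $M_\nu$.

\smallskip
{\it Step 2. Averaging.} Translate the actions so that $I(y_\nu,\eps)$ becomes
the origin. For $|I|<\rho^{5/4}$ and $0<|m|\le\rho^{-\kappa}$, inequality
(\ref{eq:dio}) gives $|m\cdot dh_\nu|\ge c\rho|m|^{-\tau}/2$. Let $f_{\nu,m}$
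be the Fourier coefficients of $f_\nu$, and put
$$
\chi=-\sum_{0<|m|\le\rho^{-\kappa}}
\frac{f_{\nu,m}\,e^{im\cdot\theta}}{i\,m\cdot dh_\nu}.
$$
Then $|\chi|\le\rho^{18}$. We halve the radius in $I$ and decrease the width
in $\theta$ by $2\rho^{\kappa/2}$. In Cauchy's estimates each derivative then
costs at most a factor $\rho^{-2}$.

Let $\phi$ be the time-one map of $\pm X_\chi$, with the sign which cancels
the modes appearing in $\chi$. It is $C\rho^{14}$-close to the identity in
$C^1$, and is the identity for $\eps=0$. For $\tilde\Psi=\Psi_\nu\circ\phi$ we
have $H\circ\tilde\Psi=\tilde h+\tilde f$, with $\tilde h=h_\nu+f_{\nu,0}$. By
Taylor's formula along the flow, $\tilde f$ consists of the Fourier tail of
$f_\nu$ and of brackets of $\chi$ with $f_\nu$ and with its truncation. Hence
$$
|\tilde f|\le\rho^{-C}\exp(-c\rho^{-\kappa/2})+\rho^{33}\le\rho_{\nu+1}^{20}.
$$

{\it Step 3. Recentering.} Let $\Pi$ be the closed polydisc of radius
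$\rho_{\nu+1}$ centered at $(y_\nu,\theta_\nu)$. For $(y,\theta)\in\Pi$, let
$\tilde I(y,\eps)=O(\rho_{\nu+1})$ solve $d\tilde h=y$, and let $U(y,\theta)$
be the $N$-jet of $u\circ\tilde\Psi(\tilde I(y,\eps),\theta,\eps)$. The curve
selected in Step 1 is now $\eps\mapsto\phi^{-1}(0,\theta_\nu)$. In the
coordinates $(y,\theta)$ it has the form $(y_\nu,\theta_\nu)+\xi(\eps)$, where
$\xi(0)=0$ and each component of $\xi$ has norm at most
$\rho^{13}\le\rho\,\rho_{\nu+1}$. Taylor's formula and Cauchy's inequalities
give
$$
M_\nu\le\Bigl\|\sum_{\beta}
\frac{\partial^\beta U(y_\nu,\theta_\nu)}{\beta!}\,\xi^\beta\Bigr\|
\le(1-\rho)^{-2n}\max_\Pi\|U\| .
$$
Let $(x_{\nu+1},\theta_{\nu+1})\in\Pi$ attain the maximum. Let $\Psi_{\nu+1}$
be $\tilde\Psi$ composed with the translation by $\tilde I(x_{\nu+1},\eps)$.
It is defined on the required domain, because $C\rho_{\nu+1}<\rho^{5/4}/2$.
Then (\ref{eq:ind}) holds at stage $\nu+1$, and so does (\ref{eq:mono}).

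\smallskip
{\it Step 4. The limit.} At step $\nu$, the quantities $x_\nu$, $\theta_\nu$
and $\Psi_\nu(0,\cdot,\cdot)$ change by at most $C\rho_\nu$. So they converge
to limits $x$, $\theta_\infty$ and $K$. On $\bbT_{\sigma'}$ the map $K$ is
$C\rho_0$-close in $C^1$ to $\theta\mapsto(0,\theta)$, and it satisfies
(\ref{eq:K}) by (\ref{eq:ind}).

Since $|x-y_\nu|\le C\rho_{\nu+1}$, inequality (\ref{eq:dio}) gives
$|m\cdot x|\ge c\rho_\nu|m|^{-\tau}/2$ for $0<|m|\le\rho_\nu^{-\kappa}$. If
also $|m|>\rho_{\nu-1}^{-\kappa}$, then $\rho_\nu>|m|^{-3/(2\kappa)}$. So $x$
is Diophantine, and $K\in\mathcal K$.

Only $u_0,\dots,u_N$ enter $M_\nu$, so $M_\nu$ tends to
$\|u(K(\theta_\infty,\eps),\eps)\|\le2M$. For small $\rho_0$ we have
$\prod(1-\rho_\nu)^{-2n}\le2$, and (\ref{eq:mono}) gives $M_0\le4M$. Since $N$
and the point of $W'$ were arbitrary, the lemma follows.
\end{proof}

{\it Remarks}. Suppose that $a\cdot I+\eps F_1+\cdots$ generates a circle
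symmetry. The Fourier coefficients then satisfy
$(m\cdot\omega)F_{1,m}=(a\cdot m)H_{1,m}$. So $a\cdot m=0$ whenever $D_m$
meets the domain and $H_{1,m}$ does not vanish identically on it. We apply
this to two examples, near a nonresonant torus $\{I=I_*\}$.

1) {\it The bound $2k-n$ is sharp.} Let $2r\le n$, and let $V$ be a real
analytic function on $\bbT^2$ with no vanishing Fourier coefficient. The
Hamiltonian
$$
H=\tfrac12|I|^2+\eps\sum_{j=1}^rV(\theta_{2j-1},\theta_{2j})
$$
has $n-r$ obvious independent integrals. Every circle symmetry has
$a_1=\dots=a_{2r}=0$. So the largest torus has dimension $n-2r$, and by
Theorem \ref{thm:main} we have $k=n-r$.

2) {\it Theorem \ref{thm:main} fails for indefinite $h''$.} Let $n=3$,
$h=I_1I_3-I_2^2$ and $l(t)=(1,t,t^2)$. Choose $I_*$ in the region where $h<0$
and $I_1\ne0$. Let $g(I)$ and $g'(I)$ be the two roots in $t$ of
$l(t)\cdot\omega(I)=I_1t^2-2I_2t+I_3$. The level sets of $(h,g)$ are lines of
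direction $l(g)$. For a fraction $t'=p/q$ in lowest terms put
$m_{t'}=(q^2,pq,p^2)$, and let
$$
\beta(\theta,t)=\sum_{|t'-g(I_*)|<1}
e^{-|m_{t'}|}\cos(m_{t'}\cdot\theta)\,(0,1,t+t').
$$
Define analytic functions $H,G$ implicitly by
$(H,G)=(h,g)\bigl(I-\eps\beta(\theta,G)\bigr)$.

A common level set of $H$ and $G$, with $G=t$, is given by fixing the
functions $a\cdot(I-\eps\beta(\theta,t))$ for $a\perp l(t)$. These functions
commute, because $m_{t'}$, $l(t)$ and $(0,1,t+t')$ are linearly dependent. So
the level sets are coisotropic and $\{H,G\}=0$. Thus $2k-n\ge1$.

On the other hand $H_{1,m_{t'}}=-\frac12e^{-|m_{t'}|}I_1(t'-g')$, which does
not vanish on $D_{m_{t'}}=\{g=t'\}$. The vectors $m_{t'}$ with $t'$ in any
neighborhood of $g(I_*)$ span $\bbR^3$. So $H$ has no circle symmetry.

\end{document}
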